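\documentclass{amsart}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{The sharp charged Penrose inequality at null infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
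We prove the Penrose inequality with electric and magnetic charge, with its optimal constant, for the Bondi mass of asymptotically hyperboloidal initial data sets. The horizon may have several components of either time orientation. The same argument gives the null Penrose inequality, with or without charge. For twist-free axisymmetric data we add an angular momentum term, involving a radius that depends on the data, with no loss in the constant. The proofs are reductions to a recent theorem of OpenAI on asymptotically flat data. Their main ingredient is an extension theorem that uses only the geometry of one large sphere.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper a \emph{charged initial data set} $(\Omega,g,k,\E,\B)$ is a connected oriented Riemannian 3-manifold with a symmetric 2-tensor $k$ and two divergence-free vector fields $\E,\B$, all smooth up to the boundary. The total densities $(\mu,J)$ and the matter densities $(\mu_E,J_E)$ are
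\begin{equation}
\begin{aligned}
16\pi\mu&=R_g+(\tr_gk)^2-|k|^2, & 8\pi J&=\Div_g(k-(\tr_gk)g),\\
8\pi\mu_E&=8\pi\mu-|\E|^2-|\B|^2, & 8\pi J_E&=8\pi J-2(\E\times\B)^\flat .
\end{aligned}
\end{equation}
The \emph{charged dominant energy condition} (DEC) is $\mu_E\geq|J_E|$. It is \emph{strict} where $\mu_E>|J_E|$. The closed 2-forms $\iota_\E dV$ and $\iota_\B dV$ are the \emph{flux forms}. Whenever we change the metric we keep them fixed, unless stated otherwise.

A surface $S$ with outward unit normal $\nu$ carries the induced metric $\gamma$, the null expansions $\theta_\pm=H\pm\tr_Sk$, and the 1-form $X=k(\nu,\cdot)|_{TS}$. We call $\Omega$ an \emph{exterior} if it has one end and nonempty compact boundary $\Sigma$. The boundary is \emph{trapped} if on each component either $\theta_+\leq0$ or $\theta_-\leq0$, with $\nu$ pointing into $\Omega$. The region outside an outermost apparent horizon, made of marginally outer and marginally inner trapped components, is the main example. Let $\A$ be the infimum of the areas of closed surfaces in the interior of $\Omega$ that separate $\Sigma$ from the end. Let $4\pi\Q_e$ and $4\pi\Q_b$ be the fluxes of $\E$ and $\B$ through $\Sigma$, and put
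\begin{equation}
\Q=\sqrt{\Q_e^2+\Q_b^2},\qquad r_\A=\sqrt{\frac{\A}{4\pi}},\qquad \M=\sqrt{\frac{\A}{16\pi}}+\Q^2\sqrt{\frac{\pi}{\A}}=\frac12\Big(r_\A+\frac{\Q^2}{r_\A}\Big).
\end{equation}

An exterior is \emph{asymptotically flat} if its end has Cartesian coordinates in which, for some $q>\frac12$,
\begin{equation}\label{AF}
g_{ij}-\delta_{ij}=O_2(r^{-q}),\qquad k_{ij}=O_1(r^{-1-q}),\qquad \E^i,\B^i=O_1(r^{-2}),
\end{equation}
if $\mu$ and $|J|$ are integrable, and if the limits defining the ADM energy-momentum $(E,P)$ exist. It is \emph{asymptotically hyperboloidal} if its end has polar coordinates in which
\begin{equation}\label{AH}
\begin{gathered}
g=b+\frac{\mathbf m}{r}+o_2(r^{-3}),\qquad k=b+O_1(r^{-3}),\qquad
k|_{TS_r}=r^2\sigma+\frac{\mathbf p}{r}+o(r^{-3}),\qquad \E,\B=O(r^{-2}).
\end{gathered}
\end{equation}
Here $\sigma$ is the unit round metric, $b=(1+r^2)^{-1}dr^2+r^2\sigma$, and $\mathbf m,\mathbf p$ are symmetric 2-tensors of class $C^2$ on $S^2$. Norms and covariant derivatives in \eqref{AH} are those of $b$. This class contains the Wang asymptotics \cite{Wang,Sakovich} used in \cite{ABKK,Ng}. Its energy-momentum is
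\begin{equation}\label{hypmass}
(E,P_i)=\frac1{16\pi}\int_{S^2}(1,x^i)\tr_\sigma(\mathbf m+2\mathbf p)\,dA_\sigma .
\end{equation}

We shall need much less than \eqref{AH}. Consider spheres $S_j\cong S^2$, numbers $R_j\to\infty$, and smooth functions $\lambda_j$ on $S_j$. They form a \emph{Bondi sequence} if, dropping the index $j$,
\begin{equation}\label{Bondi}
R\big(R^{-2}\gamma-\sigma\big)\to c,\qquad R\big(Re^{\mp\lambda}\theta_\pm-2\big)\to a_\pm,\qquad R(X-d\lambda)\to\xi,\qquad R^3(\E_\nu^2+\B_\nu^2)\to0 .
\end{equation}
The first limit is in $C^2(S^2)$ and the others are uniform. The function $\lambda$ is a boost of the normal frame. The energy-momentum of the sequence is
\begin{equation}\label{Bondimass}
E=-\frac1{16\pi}\int_{S^2}(a_++a_-+\tr_\sigma c)\,dA_\sigma,\qquad
P_i=\frac1{16\pi}\int_{S^2}\big((a_+-a_-)x^i-2\langle\xi,dx^i\rangle\big)\,dA_\sigma .
\end{equation}
Compare the large-sphere limits in \cite{CWY}. An exterior has a \emph{Bondi end} if it is exhausted by compact connected regions $\Omega_j$ with $\del\Omega_j=\Sigma\sqcup S_j$, where $S_j$ is a Bondi sequence. By Appendix \ref{app:ends}, the ends \eqref{AH} are Bondi ends, and for them \eqref{Bondimass} equals \eqref{hypmass}. For the spheres of a Bondi--Sachs coordinate system, \eqref{Bondimass} is the Bondi energy-momentum. In every setting we write $m=\sqrt{E^2-|P|^2}$.

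Penrose's argument from cosmic censorship \cite{Penrose} predicts, for axisymmetric data with conserved angular momentum $\J$, that
\begin{equation}\label{KN}
m^2\geq\M^2+\frac{4\pi\J^2}{\A}\qquad\text{whenever}\qquad \A\geq4\pi\sqrt{\Q^4+4\J^2}.
\end{equation}
Symmetry is not expected to be needed when the last term is omitted. For $k=0$ the inequality is due to Huisken--Ilmanen \cite{HI} and Bray \cite{Bray}, and with charge to Khuri--Weinstein--Yamada \cite{KWY}. For general $k$, Allen--Bryden--Kazaras--Khuri \cite{ABKK} obtained a universal small constant in both the flat and the hyperboloidal setting. Ng \cite{Ng} included charge and, for twist-free axisymmetric data, angular momentum. The main theorems of \cite{Ng} read
\begin{equation}\label{Ng}
E\geq\mathcal C\Big[\M^2+\frac{\J^2\sqrt{\A}}{\mathcal R_\eta(S_{R_*})^3}\Big]^{1/2},\qquad\mathcal C=3.3701\times10^{-4}.
\end{equation}
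Here $R_*$ is a large radius depending on the data, and the axial radius satisfies $\mathcal R_\eta(S_R)/R\to1$ as $R\to\infty$. The sharp asymptotically flat inequality has since been proved in preprints of OpenAI \cite{OAIn,OAIc}. We use the following statement without reproving it, and our three main theorems depend on it.

\begin{theorem}[{\cite[\S2]{OAIc}}]\label{thm:input}
An asymptotically flat exterior with trapped boundary that satisfies the DEC has $E>|P|$ and
\begin{equation}\label{main}
E\geq\sqrt{|P|^2+\Q^2},\qquad r_\A\leq m+\sqrt{m^2-\Q^2}.
\end{equation}
\end{theorem}

The competitors for the area in \cite{OAIc} may touch $\Sigma$. Pushing them off $\Sigma$ shows that their infimum is at least our $\A$. When $\A>0$ and $\A\geq4\pi\Q^2$, the inequalities \eqref{main} give $m\geq\M$.

Less is known at null infinity. The preprint \cite{OAIb} proves $m\geq\sqrt{\A/16\pi}$, without charge, for the hyperboloidal class of Cha--Khuri--Sakovich \cite{CKS}, assuming $E>|P|$. On null hypersurfaces the inequality is known in the shear-free case \cite{Sauter}, near Schwarzschild \cite{Alexakis,Le}, and under convexity conditions on a foliation \cite{Roesch}; see also \cite{MarsSoria}. The version for null shells in Minkowski space was proved in \cite{WanWang}. With rotation, \eqref{KN} is proved in \cite{OAIk} for asymptotically flat electrovacuum data with a connected, outermost, outer area-minimizing horizon.

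Our first result is the sharp charged inequality for the Bondi mass.

\begin{theorem}\label{thm:Bondi}
Let $(\Omega,g,k,\E,\B)$ be an exterior with trapped boundary that satisfies the DEC. If it has a Bondi end, and in particular if it is asymptotically hyperboloidal, then \eqref{main} holds. Hence, if $\A>0$ and $\A\geq4\pi\Q^2$,
\begin{equation}
m\geq\sqrt{\frac{\A}{16\pi}}+\Q^2\sqrt{\frac{\pi}{\A}} .
\end{equation}
\end{theorem}

\begin{remark}
Hyperboloidal slices of Reissner--Nordstr\"om give equality (Appendix \ref{app:ends}). Compared with the hyperboloidal case of \eqref{Ng} for $\J=0$, the constant becomes $1$, the energy is replaced by the invariant mass, and magnetic fields are allowed. Compared with \cite{OAIb}, the theorem includes charge, does not assume $E>|P|$, and allows nonzero asymptotic shear $c$. We do not study the case of equality.
\end{remark}

Next we include rotation, under the symmetry hypotheses of \cite{Ng}. An exterior with $\B=0$ is \emph{twist-free axisymmetric} if a $U(1)$ action on $\Omega$ preserves the data and its generator $\eta$ satisfies
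\begin{equation}
\eta^\flat\wedge d\eta^\flat=0,\qquad J(\eta)=0,\qquad\eta=\del_\phi\ \text{ in the asymptotic chart}.
\end{equation}
(Charts adapted to $\eta$ are discussed in \cite[Lemma 3.1]{Ng}.) Then $\J=\frac1{8\pi}\int_{S_r}k(\eta,\nu)\,dA$ is independent of $r$. In the asymptotically flat case we assume, as \cite{Ng} does, that $k=O_1(r^{-2-q})$, and we take $q\leq1$. In the hyperboloidal case we set $q=1$.

\begin{theorem}\label{thm:rot}
Let $(\Omega,g,k,\E)$ be a twist-free axisymmetric exterior, asymptotically flat or hyperboloidal, with trapped boundary and satisfying the DEC. Suppose $\J\neq0$ and $\A\geq4\pi\sqrt{\Q^4+4\J^2}$. Then
\begin{equation}\label{rot}
m^2\geq\M^2+\frac{\J^2}{L^2}\qquad\text{for every}\qquad L\geq C\big(1+|\J|^{-2/(2q-1)}\big).
\end{equation}
The constant $C$ depends only on $E$, on the exponent, radius and constants in the decay conditions, and on the maximum of $|\eta|$ outside the end.
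\end{theorem}

\begin{remark}
Taking $L^2=\mathcal R_\eta(S_{R_*})^3/\sqrt\A$ shows that \eqref{Ng} holds with $\mathcal C=1$, in both settings, once $R_*$ is large enough. Our threshold for $R_*$ differs from that of \cite{Ng}. For the radius used there, \cite[Proposition 3.1]{Ng} gives $\J^2\leq36E\,\mathcal R_\eta(S_{R_*})^3$. Together with $\M\leq E$ and $\A\leq16\pi E^2$, this yields $\mathcal C=1/17$.
\end{remark}

\begin{remark}
Theorem \ref{thm:rot} falls short of \eqref{KN}, where $L=r_\A$, and we do not prove \eqref{KN}. In the range of \eqref{KN} one has $4\pi\J^2/\A\leq\A/16\pi\leq\M^2$. So Theorems \ref{thm:input} and \ref{thm:Bondi} give $m\geq2^{-1/2}(\M^2+4\pi\J^2/\A)^{1/2}$ with no symmetry assumption.
\end{remark}

Condition \eqref{Bondi} also makes sense for spheres in a spacetime. Choose outward null normals $\ell_+$ (future-directed) and $\ell_-$ (past-directed) with $\langle\ell_+,\ell_-\rangle=2$. Let $\theta_\pm$ be their expansions and $X=\frac12\langle\nabla\ell_+,\ell_-\rangle$. On a slice with future normal $n$, the choice $\ell_\pm=\nu\pm n$ recovers the earlier definitions. Replacing $\ell_\pm$ by $e^{\mp\lambda}\ell_\pm$ produces the boosted quantities in \eqref{Bondi}.

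\begin{theorem}\label{thm:null}
Consider an oriented and time-oriented spacetime with a source-free Maxwell field, possibly zero, whose remaining stress-energy satisfies the dominant energy condition. Let $\mathcal N\cong[0,\infty)\times S^2$ be a smooth null hypersurface with generator $\ell_-=\del_s$ and spacelike sections $\Sigma_s$. Suppose that $\theta_+\leq0$ on $\Sigma_0$ and that $\Sigma_{s_j}$ is a Bondi sequence for some $s_j\to\infty$. Then \eqref{main} holds with $\A=|\Sigma_0|$. In particular $m\geq\sqrt{|\Sigma_0|/16\pi}$.
\end{theorem}

Reversing time gives the corresponding statement at future null infinity.

The plan of replacing the end while controlling the enclosing area is that of \cite{OAIb}. There the slice is bent across a long annulus in a rest frame, and the mass aspect is averaged by a heat equation, as in Bartnik's quasi-spherical metrics \cite{Bartnik}. We keep the heat equation but do no bending. We cut the data along one sphere and attach an explicit end at a boosted corner, which can then be smoothed. The new end is allowed to carry linear momentum. Nothing is used about the hypersurface beyond the sphere, and this is why radiating slices and null hypersurfaces can be treated.

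\section{Smoothing a boosted corner}\label{sec:corner}

This section shows how to join two charged data sets along a surface without violating the DEC. Corner conditions of this kind go back to Miao \cite{Miao}. Spacetime versions appear in \cite{KKL,JangWood}, with a boost in \cite{KKL}. We need a version that is local, includes the Maxwell fields, and controls area.

\subsection{The strict energy condition}

\begin{lemma}\label{lem:strict}
Let $\Omega$ be a compact charged data set satisfying the DEC, with $\del\Omega=\Sigma\sqcup S$, both parts nonempty and $\Sigma$ trapped. There are arbitrarily $C^\infty$-small perturbations with the same flux forms and with metric at least $g$, for which the DEC is strict and $\Sigma$ is trapped.
\end{lemma}

\begin{proof}
Solve $-\Delta v=t$ with $v=1$ on $\Sigma$ and $v=0$ on $S$. For small $t>0$ we have $v\geq0$ and, by the Hopf lemma, $\del_\nu v<0$ on $\Sigma$. Put $\varphi=1-e^{-\Lambda v}$ with $4\Lambda t>\max|k|^2$. Then
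\[
-\Delta\varphi-|k||\nabla\varphi|=\Lambda e^{-\Lambda v}\big(t+\Lambda|\nabla v|^2-|k||\nabla v|\big)>0 .
\]
For $\delta>0$ let $u=1+\delta\varphi\geq1$, $\tilde g=u^4g$ and $\tilde k=u^2k$. In corresponding orthonormal frames,
\[
8\pi u^4(\tilde\mu_E,\tilde J_E)=8\pi(\mu_E,J_E)+(1-u^{-4})\big(|\E|^2+|\B|^2,\,2\E\times\B\big)+\frac4u\big(-\Delta u,\,k(\nabla u,\cdot)\big).
\]
The first two terms are future causal and the last is future timelike. Also $\tilde\theta_\pm=u^{-2}(\theta_\pm+4u^{-1}\del_\nu u)$ on $\Sigma$. Take $\delta$ small.
\end{proof}

\subsection{The corner}

\begin{proposition}\label{prop:corner}
Let $\Omega_1$ be a charged data set with a compact boundary component $S$ and normal pointing out of $\Omega_1$. Let $\Omega_2=[0,\infty)\times S$ be a charged data set with metric $N^2ds^2+\gamma_s$ and normal $N^{-1}\del_s$. Suppose both satisfy the strict DEC and induce the same metric $\gamma_0$ and the same flux forms on $S$. Suppose that for some smooth function $\lambda$ on $S$ the jumps
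\[
D_\pm=e^{\mp\lambda}\theta_\pm^{(1)}-\theta_\pm^{(2)},\qquad D_0=X^{(2)}-(X^{(1)}-d\lambda)
\]
satisfy $D_\pm>0$ and $D_+D_->|D_0|^2$. Then for every $\beta>0$ there are smooth charged data on $\Omega_1\cup_S\Omega_2$, satisfying the DEC, which agree with the given data outside a collar $[0,s_0]\times S$. On the collar the metric has the form $\tilde N^2ds^2+\tilde\gamma_s$, with $d\tilde A_s\geq(1-\beta)\,dA_0$.
\end{proposition}

\begin{proof}
We first choose variables in which a rapid boost costs nothing. Take any data with metric $N^2ds^2+\gamma_s$, and any function $\lambda(s,x)$. Write the flux forms as $\Phi_a+ds\wedge\varpi_a$ for $a=1,2$, with $\Phi_a,\varpi_a$ tangent to the leaves. Let $\hat A$ and $\hat k$ be the trace-free parts of the second fundamental form of the leaves and of $k|_{TS}$. Set
\begin{equation}\label{vars}
\theta'_\pm=e^{\mp\lambda}\theta_\pm,\qquad X'=X-d_S\lambda,\qquad\kappa=Nk(\nu,\nu)-\del_s\lambda,
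\end{equation}
and $w=(N,\lambda,\kappa,\theta'_+,\theta'_-,X',\hat A,\hat k,\varpi_1,\varpi_2)$. Then
\begin{equation}\label{ode}
\del_s\gamma=N(H\gamma+2\hat A),\qquad\del_s\Phi_a=d_S\varpi_a,\qquad\text{where }\ H=\tfrac12(e^\lambda\theta'_++e^{-\lambda}\theta'_-).
\end{equation}
Conversely, any smooth $w$ with $N>0$, together with initial values of $\gamma$ and $\Phi_a$, determines charged data through \eqref{vars} and \eqref{ode}, as long as the solution $\gamma$ exists. In this direction $\hat A$ and $\hat k$ may be arbitrary symmetric tensors, of which we take the $\gamma$-trace-free parts.

Consider the triple
\[
\T=(\T_+,\T_-,\T_0)=8\pi N\Big(e^{-\lambda}\big(\mu_E+J_E(\nu)\big),\ e^{\lambda}\big(\mu_E-J_E(\nu)\big),\ J_E|_{TS}\Big).
\]
The strict DEC says exactly that $\T_\pm>0$ and $\T_+\T_->|\T_0|_\gamma^2$. When \eqref{vars} is substituted into \eqref{structure}, the terms containing $\del_s\lambda$ cancel, and
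\begin{equation}\label{triple}
\T=(-\del_s\theta'_+,\,-\del_s\theta'_-,\,\del_sX')+\mathcal R .
\end{equation}
Here $\mathcal R$ is a smooth function of $w,\gamma,\Phi_a$ and of their derivatives along $S$ up to order two.

Use Gaussian coordinates $s\leq0$ in $\Omega_1$. Let $w_1$ be the variables of $\Omega_1$ for the given $\lambda$, taken independent of $s$, and extend $w_1$ smoothly to small $s>0$. Let $w_2$ be the variables of $\Omega_2$ for $\lambda=0$. Choose $s_0$ so that $dA_s\geq(1-\beta/2)dA_0$ in $\Omega_2$ for $s\leq s_0$. Fix a smooth $\zeta$ with $\zeta=0$ on $(-\infty,0]$, $\zeta=1$ on $[1,\infty)$ and $\zeta'>0$ on $(0,1)$. For small $\delta>0$ put
\[
w=\big(1-\zeta(s/\delta)\big)w_1+\zeta(s/\delta)\,w_2,
\]
and solve \eqref{ode} from the common values at $s=0$. This extends $\Omega_1$ smoothly. On $[0,\delta]$, $w$ is bounded in each $C^l(S)$ uniformly in $\delta$, so $\gamma$ and $\Phi_a$ stay within $O(\delta)$ of their initial values in each $C^l(S)$.

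Let $\T^{(1)},\T^{(2)}$ be the triples of the two given data sets at $s=0$, and let $D=(D_+,D_-,D_0)$. By compactness there is $\epsilon>0$ such that all three lie in the open convex cone
\[
\mathcal K=\{\T_\pm>0,\ \T_+\T_->(1+\epsilon)|\T_0|^2_{\gamma_0}\}
\]
at every point of $S$. For small $\delta$, membership in $\mathcal K$ implies the strict DEC on $[0,\delta]$. On this interval \eqref{triple} gives $\T=\delta^{-1}\zeta'D+\mathcal S$, where
\[
\mathcal S=\T^{(1)}+O(\delta+\zeta+\zeta')=\T^{(2)}+O(\delta+1-\zeta+\zeta').
\]
So there is $t_0>0$ such that $\mathcal S\in\mathcal K$ whenever $\delta$ is small and $s/\delta\notin[t_0,1-t_0]$. At such points $\T\in\mathcal K$ by convexity. On the remaining interval $\zeta'$ has a positive lower bound and $\mathcal S$ is bounded, so $\T\in\mathcal K$ there too once $\delta$ is small.

On $[\delta,s_0]$ we have $w=w_2$. By continuous dependence in \eqref{ode}, the new data are within $O(\delta)$ of $\Omega_2$ in every $C^l$ norm. The flux forms differ from those of $\Omega_2$ by $d\upsilon_a$, where $\upsilon_a=\int_0^\delta(\varpi_a-\varpi_a^{(2)})\,ds=O(\delta)$. Multiply $\upsilon_a$ and the differences in $g$ and $k$ by a fixed cutoff in $s$ that equals $1$ for $s\leq s_0/2$ and vanishes near $s_0$. The result joins $\Omega_2$ smoothly and has closed flux forms. It satisfies the DEC for small $\delta$, because the strict DEC is an open condition. Finally $\tilde\gamma_s=\gamma_s+O(\delta)$ throughout the collar, which gives the area bound.
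\end{proof}

\section{Asymptotically flat extensions of large spheres}\label{sec:ext}

For a compact data set with boundary $\Sigma\sqcup S$, let $\A(\Omega)$ be the infimum of the areas of closed surfaces separating $\Sigma$ from $S$. The co-area formula and the smoothing of characteristic functions give
\begin{equation}\label{coarea}
\A(\Omega)=\inf\Big\{\int_\Omega|\nabla u|\,dV:\ u=1\text{ on }\Sigma,\ u=0\text{ on }S\Big\}
\end{equation}
over smooth $u$. The same holds for an exterior, with $u$ compactly supported. The main result of this section does not rely on Theorem \ref{thm:input}.

\begin{theorem}\label{thm:ext}
Let $\Omega_j$ be compact charged data sets satisfying the DEC, with $\del\Omega_j=\Sigma_j\sqcup S_j$. Suppose $\Sigma_j$ is nonempty and trapped, and $S_j$ is a Bondi sequence with energy-momentum $(E,P)$. Given $\beta\in(0,1)$, for all large $j$ there is an asymptotically flat exterior $\widehat\Omega$ with trapped boundary, satisfying the DEC and having the same charges as $\Omega_j$, such that
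\[
\A(\widehat\Omega)\geq(1-\beta)\A(\Omega_j),\qquad|\widehat E-E|+|\widehat P+P|\leq C\beta .
\]
The constant $C$ is universal.
\end{theorem}

The sign in front of $P$ reflects only the conventions in \eqref{hypmass} and in the ADM integral.

\begin{proof}
\emph{Step 1: normalization.} Apply Lemma \ref{lem:strict} to each $\Omega_j$, with perturbations so small that the limits \eqref{Bondi} are unchanged. This does not decrease $\A(\Omega_j)$, so we may assume that the DEC is strict. Put $\eps=1/R_j$. Multiply $g$ by $\eps^2$, and multiply $k$ and the flux forms by $\eps$. On $S_j$ we then have
\begin{equation}\label{scaled}
\gamma=\sigma+\eps c_j,\qquad e^{\mp\lambda}\theta_\pm=2+\eps a_\pm+o(\eps),\qquad X-d\lambda=\eps\xi+o(\eps),\qquad\E_\nu^2+\B_\nu^2=o(\eps),
\end{equation}
with $c_j\to c$ in $C^2$. Choose smooth $\bar c,\bar a_\pm,\bar\xi$, independent of $j$, with
\begin{equation}\label{approx}
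\|c-\bar c\|_{C^2}<\beta,\qquad2\beta<a_\pm-\bar a_\pm<3\beta,\qquad|\xi-\bar\xi|_\sigma<\beta .
\end{equation}
In the rest of the proof, traces, divergences and Laplacians on $S^2$ refer to $\sigma$. Constants in $O(\cdot)$ may depend on the choices in \eqref{approx} but not on $j$.

\emph{Step 2: the new end.} Fix a cutoff $\chi(r)$ with $\chi=1$ near $r=1$ and $\chi=0$ for $r\geq2$. For a symmetric tensor $h$ on $S^2$ define
\[
G[h]=\tfrac14\chi\,(\Div\Div h-\Delta\tr h-\tr h)-\tfrac14(r^2\chi''+3r\chi')\tr h .
\]
It vanishes for $r\geq2$ and satisfies $|G[h]|\leq C_1\|h\|_{C^2}$, with $C_1$ universal. Let $M_0$ solve
\begin{equation}\label{heat}
\del_rM_0=\frac1{2r}\Delta M_0-G[\bar c\,],\qquad M_0|_{r=1}=-\tfrac14(\bar a_++\bar a_-).
\end{equation}
This is a heat equation in the variable $\frac12\log r$, and the first positive eigenvalue of $-\Delta$ is $2$. Hence $M_0=M_\infty+O(r^{-1})$ for a constant $M_\infty$, and the same bound holds after applying any number of angular derivatives and of $r\del_r$. We integrate \eqref{heat}, using $\chi+3r\chi'+r^2\chi''=(r\chi+r^2\chi')'$, to find
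\begin{equation}\label{Minfty}
M_\infty=-\frac1{16\pi}\int_{S^2}(\bar a_++\bar a_-+\tr\bar c)\,dA_\sigma .
\end{equation}
Put $\Lambda=4C_1+1$ and
\[
M=M_0+\Lambda\beta\Big(1-\frac1r\Big),\qquad T=\frac1{r^2}\Big[\frac{\bar a_+-\bar a_-}2+\Big(1-\frac1r\Big)\Div\bar\xi\Big].
\]
On $[1,\infty)\times S^2$ define
\begin{equation}\label{end}
\begin{gathered}
g=N^2dr^2+\gamma_r,\qquad N=1+\frac{\eps M}r,\qquad\gamma_r=r^2(\sigma+\eps\chi c_j),\\
k=\frac{\eps T}2\big(\gamma_r-\nu^\flat\otimes\nu^\flat\big)+\frac\eps{r^2}\big(\nu^\flat\otimes\bar\xi+\bar\xi\otimes\nu^\flat\big),
\end{gathered}
\end{equation}
where $\nu^\flat=N\,dr$. As flux forms take the pullbacks of those on $S_j$ under the projection to $S^2$. The fields are then radial, so $\E\times\B=0$ and $|\E|^2+|\B|^2=o(\eps)r^{-4}$.

\emph{Step 3: the energy condition.} Up to $O(\eps^2)$, the leaves have Gauss curvature and mean curvature
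\[
K=\frac1{r^2}\Big(1+\frac{\eps\chi}2(\Div\Div c_j-\Delta\tr c_j-\tr c_j)\Big),\qquad H=\frac2r-\frac{2\eps M}{r^2}+\frac\eps2\chi'\tr c_j .
\]
The trace-free part of their second fundamental form is $O(\eps)$. Inserting this in \eqref{scalar} gives
\[
16\pi\mu=\frac{4\eps}{r^2}\Big(\del_rM-\frac{\Delta M}{2r}+G[c_j]\Big)+O(\eps^2r^{-4})
=\frac{4\eps}{r^2}\Big(\frac{\Lambda\beta}{r^2}+G[c_j-\bar c\,]\Big)+O(\eps^2r^{-4}).
\]
The remainder involves only two derivatives of $c_j$. It decays as stated because $g$ differs from the Euclidean metric by $O_2(\eps r^{-1})$ and $k=O_1(\eps r^{-2})$. For large $j$ we have $\|c_j-\bar c\|_{C^2}<\beta$, and the choice of $\Lambda$ gives
\[
16\pi\mu\geq4\eps\beta r^{-4}-O(\eps^2r^{-4}).
\]
For the momentum we use \eqref{normal} and \eqref{tangent} with $\tau=\eps T$, $k(\nu,\nu)=-\eps T/2$ and $X=\eps\bar\xi/r^2$. The coefficients of $\eps$ in the normal and tangential components of $8\pi J$ are
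\[
-\del_rT-\frac{2T}r+\frac{\Div\bar\xi}{r^4}=0,\qquad\Big(\del_r+\frac2r\Big)\frac{\bar\xi}{r^2}+\frac12dT-\frac12dT=0 .
\]
Hence $|J|=O(\eps^2r^{-4})$, and the strict DEC holds on the whole end for large $j$.

\emph{Step 4: gluing.} At $r=1$ the data \eqref{end} induce the metric $\sigma+\eps c_j$ and the flux forms of $S_j$. They have $\theta_\pm=2+\eps\bar a_\pm+O(\eps^2)$ and $X=\eps\bar\xi$. By \eqref{scaled} and \eqref{approx},
\[
D_\pm\geq\eps(2\beta-o(1)),\qquad|D_0|\leq\eps(\beta+o(1)).
\]
So Proposition \ref{prop:corner} applies for large $j$, with $s=r-1$. Let $\widehat\Omega$ be the glued data with the scaling undone. Its boundary is trapped, and its charges are those of $\Omega_j$.

\emph{Step 5: energy-momentum.} The end satisfies \eqref{AF} with $q=1$, and $\mu,|J|=O(r^{-4})$. The ADM energy of \eqref{end} is $\eps\lim_{r\to\infty}M$. In the momentum integral, $(k-(\tr_gk)g)(\nu,\del_i)=-\eps Tx^i+O(r^{-3})$, where $x\in S^2$. Undoing the scaling multiplies both by $1/\eps$, so
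\[
\widehat E=M_\infty+\Lambda\beta,\qquad\widehat P_i=-\frac1{16\pi}\int_{S^2}\big((\bar a_+-\bar a_-)x^i-2\langle\bar\xi,dx^i\rangle\big)\,dA_\sigma .
\]
Comparing with \eqref{Bondimass} by means of \eqref{approx} and \eqref{Minfty} gives the stated estimate.

\emph{Step 6: area.} The area form of $\gamma_r$ increases with $r$ when $\eps$ is small. So outside $\Omega_j$ the glued metric has the form $N^2ds^2+\gamma_s$ with $dA_s\geq(1-\beta)dA_0$. Let $u$ be smooth and compactly supported on $\widehat\Omega$, with $u=1$ on $\Sigma_j$. Then
\[
\int_{\widehat\Omega\setminus\Omega_j}|\nabla u|\,dV\geq\int_0^\infty\!\!\int_{S^2}|\del_su|\,dA_s\,ds\geq(1-\beta)\int_{S_j}|u|\,dA .
\]
Cutting $u$ off in a thin collar of $S_j$ and using \eqref{coarea} shows that $\int_{\Omega_j}|\nabla u|+\int_{S_j}|u|\geq\A(\Omega_j)$. Therefore $\int_{\widehat\Omega}|\nabla u|\geq(1-\beta)\A(\Omega_j)$.
\end{proof}

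\begin{corollary}\label{cor:seq}
In Theorem \ref{thm:ext}, suppose that every $\Omega_j$ has charge $\Q$ and that $\liminf\A(\Omega_j)\geq\A$. Then \eqref{main} holds.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:input} to $\widehat\Omega$, with $j$ large depending on $\beta$, and let $\beta\to0$.
\end{proof}

\section{Trading angular momentum for charge}\label{sec:rot}

Throughout this section the data are those of Theorem \ref{thm:rot}. The part of $k$ that carries angular momentum acts as a positive energy density, a fact also used in \cite[\S3]{Ng} and \cite{OAIk}. We remove this part and spend the released energy on a larger electric field. Away from the axis set
\[
e=\eta/|\eta|,\qquad l=k(e,\cdot)-k(e,e)e^\flat,\qquad k_0=k-e^\flat\otimes l-l\otimes e^\flat .
\]

\begin{lemma}\label{lem:even}
The tensor $k_0$ extends smoothly over the axis. In the flat case it has the same decay as $k$, and in the hyperboloidal case $k_0-g$ has the same decay as $k-g$. The data $(g,k_0)$ have densities $\mu+|l|^2/8\pi$ and $J$, and invariant surfaces keep their null expansions. The field $V=(k-k_0)(\eta,\cdot)^\sharp$ is divergence-free, has flux $8\pi\J$, and satisfies $|V|=|\eta||l|$.
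\end{lemma}

\begin{proof}
The invariant form $\vartheta=\eta^\flat/|\eta|^2$ satisfies $\vartheta(\eta)=1$ and $\vartheta\wedge d\vartheta=0$, so it is closed. Off the axis we write $\vartheta=d\phi$ locally, and $\phi\mapsto-\phi$ is an isometry. Near a point of the axis, take equivariant cylindrical coordinates $(\varrho,z,\phi)$. A smooth invariant metric has $\eta^\flat=\varrho^2(F_1\,d\phi+F_2\,\varrho\,d\varrho+F_3\,dz)$, where the $F_i$ are smooth and invariant and $F_1>0$. Thus $\vartheta-d\phi$ is smooth and closed, and equals $df$ for a smooth invariant $f$. After replacing $\phi$ by $\phi+f$, the map $\phi\mapsto-\phi$ is again a smooth isometry.

In both cases this local isometry $\rho$ keeps each point on its orbit, and $k_0=\frac12(k+\rho^*k)$. This gives smoothness and decay. The momentum density of $k_0$ is $\frac12(J+\rho^*J)$, which equals $J$ since $J(\eta)=0$. The statements on $\mu$ and $\theta_\pm$ follow from $|k|^2=|k_0|^2+2|l|^2$, because $k-k_0$ has zero trace on the whole tangent space and on planes containing $e$. As $k-k_0$ is trace-free and divergence-free and $\eta$ is Killing, $\Div V=0$. Finally $k_0(\eta,\nu)=0$ on coordinate spheres, so $V$ has flux $8\pi\J$.
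\end{proof}

In the next statement and its proof, $C$ and the meaning of ``large $L$'' depend only on the quantities listed in Theorem \ref{thm:rot}.

\begin{proposition}\label{prop:trade}
For large $L$ there are data $(\tilde g,\tilde k,\tilde\E)$ on $\Omega$ that satisfy the DEC, have trapped boundary, and are asymptotically flat or have a Bondi end, such that
\[
\tilde g\geq g,\qquad\tilde\Q^2=\Q^2+\frac{4\J^2}{L^2},\qquad\tilde P=P,\qquad E\leq\tilde E\leq E+CL^{-1-2q}.
\]
\end{proposition}

\begin{proof}
We have $|V|\leq Cr^{-1-q}$ on the end. Choose $f(r)$ with $0\leq f'\leq1$ that equals $r$ for $r\leq L/4$ and is constant for $r\geq L/2$. Define $V'$ by pulling back the flux form of $V$ under $(r,x)\mapsto(f(r),x)$. Then $V'$ is divergence-free with flux $8\pi\J$. It equals $V$ inside $S_{L/4}$, and outside this sphere $|V'|\leq CL^{1-q}r^{-2}$. Put
\[
\E_L=\cos\alpha\ \E+\sin\alpha\ \frac{V'}L,\qquad(\cos\alpha,\sin\alpha)=\frac{(\Q_e,\,2\J/L)}{\sqrt{\Q^2+4\J^2/L^2}} .
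\]
This field has the required charge, and $|\E_L|^2\leq|\E|^2+|V'|^2/L^2$ by Cauchy--Schwarz. For large $L$ we have $|\eta|\leq L$ inside $S_{L/4}$, so $|V'|/L\leq|l|$ there. By Lemma \ref{lem:even}, the data $(g,k_0,\E_L)$ satisfy the DEC inside $S_{L/4}$, and outside it they satisfy
\begin{equation}\label{deficit}
8\pi(\mu_E-|J|)\geq-C_2L^{-2q}r^{-4}.
\end{equation}

We repair this deficit by adding mass far out. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,\frac18]$ and $\zeta=1$ on $[\frac14,\infty)$. Define $M(r)$ by
\[
M(0)=0,\qquad M'=2C_2L^{-\frac12-2q}r^{-\frac32}\zeta(r/L).
\]
Monotonicity of $\zeta$ gives
\begin{equation}\label{Mbounds}
M\leq12C_2L^{-1-2q}\zeta(r/L),\qquad\text{hence}\qquad\frac Mr\leq6\Big(\frac rL\Big)^{1/2}M'.
\end{equation}
Let $W=1$ in the flat case and $W=\sqrt{1+r^2}$ in the hyperboloidal case. Set $h=2Mr^{-1}W^{-4}dr^2$ and $\tilde g=g+h$. Take $\tilde k=k_0$ in the flat case and $\tilde k=k_0+h$ in the hyperboloidal case. Let $\tilde\E$ have the flux form of $\E_L$.

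This change multiplies the lapse $N=|\nabla r|^{-1}$ of the coordinate spheres by $u=(1+2Mr^{-1}W^{-4}N^{-2})^{1/2}$, and it preserves their metrics. By \eqref{scalar}, with $\Delta$ and $\nabla$ taken along the spheres,
\[
R_{\tilde g}-R_g=(u^{-2}-1)\Big(R_g-2K+\frac{2\Delta N}N\Big)+\frac{2H\nu(u)}{u^3}-\frac{2\Delta u}u-\frac{4\langle\nabla u,\nabla N\rangle}{uN}.
\]
In the Euclidean or hyperbolic model, $R_g$ is $0$ or $-6$, $K=r^{-2}$, $H=2W/r$, $\nu=W\del_r$, and $u=1+M/(rW^2)$ to first order. The part of the right side that is linear in $M$ then equals $4M'/r^2$ exactly. The quadratic terms and the deviation of $g$ from the model contribute at most
\begin{equation}\label{error}
Cr^{-q}\Big(\frac M{r^3}+\frac{M'}{r^2}\Big)\leq CL^{-q}\frac{M'}{r^2},
\end{equation}
where we used \eqref{Mbounds} and $q>\frac12$. The changes in $(\tr k)^2-|k|^2$ and in $J$ obey the same bound. To see this, note that they are controlled by $(|h|+|\nabla h|)$ times $k_0$ and its first derivative in the flat case, with the natural weights. In the hyperboloidal case the same holds with $k_0-g=\tilde k-\tilde g=O_1(r^{-3})$ in place of $k_0$. Enlarging the metric cannot increase the norm of a covector or of a 2-form. So for large $L$ the quantity $8\pi(\mu_E-|J|)$ increases by at least $M'/r^2$. For $r\geq L/4$ this is at least $C_2L^{-2q}r^{-4}$, which removes the deficit \eqref{deficit}.

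In the flat case the new data satisfy \eqref{AF}, have integrable densities, and have $\tilde P=P=0$ and $\tilde E=E+M(\infty)$. In the hyperboloidal case the coordinate spheres keep $\gamma$ and $\tr_Sk$, their mean curvature becomes $H/u$, and $X$ remains $O(r^{-2})$ in the $\sigma$-norm. By the computation in Lemma \ref{lem:AH}, they form a Bondi sequence in which $a_-$ is lowered by $4M(\infty)$ and the other limits are unchanged. Again $\tilde E=E+M(\infty)$ and $\tilde P=P$. The bound on $M(\infty)$ is in \eqref{Mbounds}.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:Bondi}]
The regions $\Omega_j$ have charge $\Q$ and satisfy $\A(\Omega_j)\geq\A$, so Corollary \ref{cor:seq} applies. Asymptotically hyperboloidal ends are covered by Lemma \ref{lem:AH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rot}]
The hypothesis on $\A$ reads $r_\A^4-\Q^4\geq4\J^2$, and it implies $r_\A^2-\Q^2\geq2\J^2/r_\A^2$. Hence $\tilde\Q\leq r_\A$ as soon as $L\geq\sqrt2\,r_\A$. This holds for large $L$, since $r_\A\leq2E$ by \eqref{main}. Apply Theorem \ref{thm:input} or Theorem \ref{thm:Bondi} to the data of Proposition \ref{prop:trade}, whose enclosing area is at least $\A$. We obtain
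\[
\tilde m\geq\frac12\Big(r_\A+\frac{\tilde\Q^2}{r_\A}\Big)=\M+\frac{2\J^2}{L^2r_\A}.
\]
Squaring and using $2\M\geq r_\A$ gives
\[
m^2+CL^{-1-2q}\geq\tilde m^2\geq\M^2+\frac{2\J^2}{L^2}.
\]
This proves \eqref{rot} once $L^{2q-1}\geq C/\J^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:null}]
By \eqref{Bondi}, $\theta_->0$ on $\Sigma_{s_j}$ for large $j$. The Raychaudhuri equation shows that the expansion of an affinely parametrized generator is nonincreasing. So $\theta_->0$ for $0\leq s\leq s_j$, and $dA_s\geq dA_0$ there.

Fix such a $j$. We tilt $[0,s_j]\times S^2$ into a spacelike hypersurface by the map
\[
\Psi_\delta(s,x)=\exp_{(s,x)}\big(\delta f(s)\ell_+\big),\qquad f(s)=e^{\Lambda s}-1 .
\]
The induced metric $g$ restricts to $\gamma_s+O(\delta)$ on the leaves, its mixed components are $O(\delta)$, and
\[
g(\del_s,\del_s)=\delta\big(4f'+2f\langle\nabla_{\ell_-}\ell_+,\ell_-\rangle\big)+O(\delta^2).
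\]
Choose $\Lambda$ so large that the bracket is positive. Then $g$ is Riemannian for small $\delta>0$, and the lapse $N$ of the leaves satisfies $N=(1-O(\delta))|\del_s|$. The induced charged data $\Omega_{j,\delta}$ satisfy the DEC, because the spacetime does. They have charge $\Q$ by Stokes' theorem. If $u=1$ at $s=0$ and $u=0$ at $s=s_j$, then
\[
\int|\nabla u|\,dV\geq\int_0^{s_j}\!\!\int_{S^2}\frac N{|\del_s|}\,|\del_su|\,dA_{g,s}\,ds\geq(1-O(\delta))\,|\Sigma_0| .
\]
So $\A(\Omega_{j,\delta})\geq(1-O(\delta))|\Sigma_0|$ by \eqref{coarea}.

The inner boundary is still $\Sigma_0$. There $\del_s\Psi_\delta=\ell_-+\delta\Lambda\ell_+$, so $\nu+n$ is a positive multiple of $\ell_+$ and the boundary is trapped. The outer boundary converges smoothly to $\Sigma_{s_j}$ as $\delta\to0$. Its null normals $\nu\pm n$ converge to $\ell_\pm$ after a suitable boost, and boosts are absorbed by $\lambda$ in \eqref{Bondi}. Hence, if $\delta_j\to0$ fast enough, the outer boundaries of $\Omega_{j,\delta_j}$ form a Bondi sequence with the original limits, and $\liminf\A(\Omega_{j,\delta_j})\geq|\Sigma_0|$. Corollary \ref{cor:seq} completes the proof.
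\end{proof}

\appendix

\section{The constraints along a foliation}\label{app:constraints}

Let $g=N^2ds^2+\gamma_s$ and $\nu=N^{-1}\del_s$. Write $A=\del_s\gamma/2N$, $k^\top=k|_{TS}$, $\tau=\tr_\gamma k^\top$ and $k_{\nu\nu}=k(\nu,\nu)$, and let $K$ be the Gauss curvature of the leaves. The operators $d,\nabla,\Div,\Delta$ act along the leaves. The Gauss equation and the variation formula for $H$ give
\begin{equation}\label{scalar}
R_g=2K-2\nu(H)-H^2-|A|^2-2N^{-1}\Delta N .
\end{equation}
This holds for any foliation with lapse $N$. Algebraically,
\[
(\tr_gk)^2-|k|^2=2k_{\nu\nu}\tau+\tau^2-|k^\top|^2-2|X|^2 .
\]
The tensor $p=k-(\tr_gk)g$ has components $p(\nu,\nu)=-\tau$, $p(\nu,\cdot)|_{TS}=X$ and $p|_{TS}=k^\top-(k_{\nu\nu}+\tau)\gamma$. Apply the identity $(\Div_gp)(Z)=\Div_g(p(Z,\cdot))-\frac12\langle p,\mathcal L_Zg\rangle$, first with $Z=\nu$ and then with $Z$ tangent to the leaves and independent of $s$. The results are
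\begin{align}
8\pi J(\nu)&=-\nu(\tau)+k_{\nu\nu}H-\langle A,k^\top\rangle+\Div X+2X(\nabla\log N),\label{normal}\\
8\pi NJ|_{TS}&=\del_sX+NHX-d(Nk_{\nu\nu})+\Div(Nk^\top)-N\,d\tau .\label{tangent}
\end{align}
Combining these identities gives
\begin{align*}
8\pi N(\mu\pm J(\nu))={}&-\del_s\theta_\pm\pm Nk_{\nu\nu}\theta_\pm-\Delta N\pm2X(\nabla N)\\
&+N\big(K\pm\Div X-|X|^2-\tfrac12\theta_+\theta_--\tfrac12|A\pm k^\top|^2\big).
\end{align*}
The Maxwell terms are algebraic in the metric and the flux forms. Therefore
\begin{equation}\label{structure}
\begin{aligned}
8\pi N(\mu_E\pm J_E(\nu))&=-\del_s\theta_\pm\pm Nk_{\nu\nu}\theta_\pm+\mathcal R_\pm,\\
8\pi NJ_E|_{TS}&=\del_sX-d(Nk_{\nu\nu})+\mathcal R_0 .
\end{aligned}
\end{equation}
Here $\mathcal R_\pm$ and $\mathcal R_0$ depend only on $N,\gamma,A,k^\top,X$, the flux forms, and derivatives of these along the leaves. They do not involve $k_{\nu\nu}$.

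\section{Examples of Bondi sequences}\label{app:ends}

\begin{lemma}\label{lem:AH}
Under \eqref{AH}, coordinate spheres with $R=r\to\infty$ and $e^\lambda=r+\sqrt{1+r^2}$ form a Bondi sequence, with $c=0$, $\xi=0$, $a_+=0$ and $a_-=-\tr_\sigma(\mathbf m+2\mathbf p)$. In particular \eqref{Bondimass} equals \eqref{hypmass}.
\end{lemma}

\begin{proof}
Each angular derivative costs at most a factor $r$ relative to a derivative measured by $b$. So $r^{-2}\gamma-\sigma=o(r^{-1})$ in $C^2(S^2)$. Next, $X=(k-g)(\nu,\cdot)|_{TS}$ is $O(r^{-2})$ in the $\sigma$-norm, and $r^3(\E_\nu^2+\B_\nu^2)=O(r^{-1})$. With $W=\sqrt{1+r^2}$,
\[
H=\frac{2W}r-\frac{3\tr_\sigma\mathbf m}{2r^3}+o(r^{-3}),\qquad\tr_Sk=2+\frac{\tr_\sigma(\mathbf p-\mathbf m)}{r^3}+o(r^{-3}).
\]
Since $(W+r)(W-r)=1$, this gives
\[
re^{-\lambda}\theta_+=2+O(r^{-3}),\qquad re^\lambda\theta_-=2-\frac{\tr_\sigma(\mathbf m+2\mathbf p)}r+o(r^{-1}).\qedhere
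\]
\end{proof}

The same computation covers the class of \cite{CKS}, whose additional radial coefficient $\mathbf m^r$ lowers $a_-$ by $2\mathbf m^r$.

In Bondi--Sachs coordinates with the usual expansions \cite{MW}, let $m_B$ be the mass aspect and $C$ the trace-free shear tensor. On an outgoing cone, with $\ell_+=\del_r$, one has $c=C$, $a_+=0$ and $a_-=-4m_B+\Div\Div C$, while $\xi$ is a constant multiple of $\Div C$. The function $\Div\Div C$ is orthogonal to $1$ and $x^i$. So \eqref{Bondimass} reduces to $\frac1{4\pi}\int(1,x^i)\,m_B\,dA_\sigma$.

Finally, let $m>\Q$, $F=1-2m/r+\Q^2/r^2$ and $r_+=m+\sqrt{m^2-\Q^2}$. On $r\geq r_+$ take
\[
g=\frac{dr^2}{F+r^2}+r^2\sigma,\qquad k=g,\qquad\E=\frac\Q{r^2}\,\nu,\qquad\B=0 .
\]
These data are electrovacuum, and $\theta_\pm=2(\sqrt{F+r^2}\pm r)/r$. Thus $\theta_-=0$ on the boundary, and the coordinate spheres form a Bondi sequence with $(E,P)=(m,0)$. Their area forms increase outward, so $r_\A=r_+$. Equality holds in the second inequality of \eqref{main}.

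\end{document}
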